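# Local limit theorems and the optimal Berry–Esseen rate for strongly mixing sequences

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider stationary sequences whose strong mixing coefficients decay at a sufficiently fast polynomial rate, and assume no other structure. For integer-valued sequences satisfying the central limit theorem, the local limit theorem holds if and only if the sums equidistribute modulo every integer. We also prove the non-lattice local limit theorem and, under a fourth moment, the Berry–Esseen bound $O(N^{-1/2})$ and Esseen's expansion. For $m$-dependent sequences we obtain the rate $O(N^{-1/2})$ in total variation under a necessary and sufficient condition.

## 1. Introduction

### Known results

Čekanavičius and Vellaisamy [4] approximate sums of 1-dependent integer-valued variables in total variation. Their stated aim is a general result with no assumptions on the structure of the summands. Their bounds need small means ($\mathbb EX_k\le 1/100$) and small covariances. Bounds from Stein's method, such as [20], instead contain a conditional smoothness term that must be estimated separately for each model.

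The underlying difficulty is to control the characteristic function of the sum away from the origin. Existing results obtain this control from extra structure, or assume it.

* **Functions of independent variables.** For finite-range functions of an i.i.d. field, Götze and Hipp [9] proved a local limit theorem whose limit is a mixture over residue classes; see also Heinrich [12]. Even 1-dependent sequences need not have this form [3]. Expansions for Bernoulli shifts are studied in [15].
* **Markov structure.** Transfer operators give local theorems for Markov chains and dynamical systems [1, 5, 6, 10, 11, 16]. Dolgopyat and Hafouta [5], working with inhomogeneous chains, list the extension to more general mixing systems as an open problem.
* **Assumed smoothness.** The expansions of [8] require an approximate Markov property and a conditional Cramér condition. Rhee [17] assumes that the characteristic function is small away from zero.

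The Berry–Esseen theorem has the same difficulty. Under exponential strong mixing, Tikhomirov [21] obtained $O(N^{-1/2}\log^2N)$. The optimal rate $O(N^{-1/2})$ is known for Harris chains [2], under uniform mixing [18], and for Bernoulli shifts [14], each with suitable quantitative hypotheses.

Prokhorov conjectured that the central limit theorem and equidistribution modulo every integer together imply the local theorem. Gamkrelidze [7] disproved this for independent, non-identically distributed summands. We prove it for stationary sequences under a mixing condition alone.

### New results

Let $(X_k)_{k\in\mathbb Z}$ be a strictly stationary real sequence, realized on $\mathbb R^{\mathbb Z}$. Write
$$S(a,b]=\sum_{a<k\le b}X_k,\qquad S_n=S(0,n],\qquad f_n(t)=\mathbb Ee^{itS_n}.$$
Let $\mathcal F(a,b]$, $\mathcal F_{\le a}$ and $\mathcal F_{>b}$ be the σ-fields generated by the indicated coordinates, and put
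$$\alpha(n)=\sup\{|\mathbb P(A\cap B)-\mathbb P(A)\mathbb P(B)|:A\in\mathcal F_{\le0},\ B\in\mathcal F_{>n}\}.$$
Thus $m$-dependence means $\alpha(m)=0$. Our hypotheses are:

**(M)** $\alpha(n)=O(n^{-10000})$.

**(C)** $(S_N-N\mu)/(\sigma\sqrt N)$ converges in law to $\mathcal N(0,1)$, for some $\mu\in\mathbb R$ and $\sigma>0$.

The exponent in (M) is not optimized. Under (M), condition (C) holds if $\mathbb E|X_0|^3<\infty$ and $\sigma^2=\sum_k\operatorname{Cov}(X_0,X_k)>0$. For $m$-dependent sequences two moments suffice [13].

Let $\varphi_N$ be the $\mathcal N(N\mu,N\sigma^2)$ density, and let $\gamma_N(s)=e^{iN\mu s-N\sigma^2s^2/2}$. For a random variable $h$, let $h_n$ be its shift by $n$ steps. Call $t$ *resonant* if
$$e^{itX_1}h_1=\lambda h\quad\text{a.s.}$$
for some constant $\lambda$ and some measurable $h$ with $|h|=1$. The resonant frequencies form a group $\mathcal R$. This is the obstruction familiar from [1, 10].

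**Theorem 1.** Assume (M) and (C). Then $\mathcal R$ is discrete and, for every $K>0$,
$$\sqrt N\int_{-K}^K\Big|f_N(t)-\sum_{r\in\mathcal R}f_N(r)\gamma_N(t-r)\Big|\,dt\longrightarrow0 .$$

**Theorem 2 (local limit theorems).** Assume (M) and (C).

(a) Let $X_0$ be integer-valued, so that $\mathcal R=(2\pi/q)\mathbb Z$ for an integer $q\ge1$. Then, uniformly in $j\in\mathbb Z$,
$$\mathbb P(S_N=j)=q\,\mathbb P(S_N\equiv j \bmod q)\,\varphi_N(j)+o(N^{-1/2}).$$
The following are equivalent:

1. $\sqrt N\sup_j|\mathbb P(S_N=j)-\varphi_N(j)|\to0$;
2. $\sum_j|\mathbb P(S_N=j)-\varphi_N(j)|\to0$;
3. $S_N$ is asymptotically uniform modulo every positive integer.

(b) For real-valued $X_0$, the relation
$$\sqrt N\sup_x|\mathbb P(x<S_N\le x+\ell)-\ell\varphi_N(x)|\to0$$
holds for all $\ell>0$ if and only if $f_N(t)\to0$ for every $t\ne0$.

**Theorem 3 (Berry–Esseen).** Assume (M), $\mathbb EX_0=0$, $\mathbb EX_0^4<\infty$ and $\sum_k\mathbb EX_0X_k>0$. Put $v_N=\mathbb ES_N^2$ and $\kappa_N=\mathbb ES_N^3$. Then
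$$\sup_x|\mathbb P(S_N\le x\sqrt{v_N})-\Phi(x)|=O(N^{-1/2}).$$
If moreover $f_N(t)\to0$ for every $t\neq0$, then uniformly in $x$,
$$\mathbb P(S_N\le x\sqrt{v_N})=\Phi(x)+\frac{\kappa_N}{6v_N^{3/2}}(1-x^2)\Phi'(x)+o(N^{-1/2}).$$

**Theorem 4 (total variation rate).** Let $(X_k)$ be stationary, integer-valued and $m$-dependent ($m\ge1$), with $\mathbb E|X_0|^3<\infty$ and $\sigma>0$. Then
$$\sum_j\big|\mathbb P(S_N=j)-q\,\mathbb P(S_N\equiv j\bmod q)\,\varphi_N(j)\big|=O(N^{-1/2}).$$
If $S_m$ is uniform modulo $q$, then $\sum_j|\mathbb P(S_N=j)-\varphi_N(j)|=O(N^{-1/2})$. Otherwise this sum does not tend to zero.

For $\mu>0$, the negative binomial law (when $\sigma^2>\mu$) and the binomial law (when $\sigma^2<\mu$) fitted in [4] are within $O(N^{-1/2})$ of $\varphi_N$ in $\ell^1$. Theorem 4 therefore decides exactly when these approximations work for a stationary sequence, with no smallness condition. Unlike [4], we do not treat non-stationary arrays, and our constants depend on the law of the sequence.

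To my knowledge, Theorems 1–3 are new even under exponential mixing, and Theorems 1, 2 and 4 are new even for general 1-dependent sequences.

The proof has two main steps. Section 3 shows that frequencies at which $f_n$ decays slowly repel each other, so that they occupy a few short intervals. Section 4 converts this into an $L^1$ bound for $f_N$ by sliding the summation window.

## 2. Notation

Constants $C,c>0$ may depend on the law of the sequence and on $K$. We write $F\in\mathcal F$ for measurability. We use the standard inequality [13]
$$|\mathbb EFG-\mathbb EF\,\mathbb EG|\le16\,\alpha(n)\|F\|_\infty\|G\|_\infty\qquad(F\in\mathcal F_{\le0},\ G\in\mathcal F_{>n}),\tag{1}$$
and Davydov's version, whose right side is $C\alpha(n)^{1-1/a-1/b}\|F\|_a\|G\|_b$.

Define
$$\nu_n(t)=\sup\{|\mathbb E[Fe^{itS_n}G]|:\ F\in\mathcal F_{\le0},\ G\in\mathcal F_{>n},\ |F|,|G|\le1\},$$
$$\tau_n(t)=\sup\Big\{\mathbb E\Big|\sum_{k=1}^nc_ke^{itS_k}\Big|^2:\ \sum|c_k|^2\le1\Big\}.$$
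Neither changes when a constant is subtracted from the $X_k$. The sequence $\nu_n$ is nonincreasing, and $|f_k|\le\nu_n$ for $k\ge n$.

The number $\tau_n(t)$ is the norm of the positive semidefinite Toeplitz matrix $M=(f_{j-k}(t))_{j,k\le n}$, where $f_{-k}=\overline{f_k}$. It is continuous and even in $t$, and nondecreasing in $n$. Moreover
$$1\le\tau_n\le n,\qquad\tau_{n+n'}\le\tau_n+\tau_{n'},\qquad\sum_{0\le k<n}|f_k|^2\le\tau_n\le2\sum_{0\le k<n}|f_k|.\tag{2}$$
Subadditivity follows from the triangle and Cauchy–Schwarz inequalities. The bound on $\sum|f_k|^2$ is the first diagonal entry of the inequality $M^2\le\tau_nM$.

Now divide $\{1,\dots,n'\}$ into consecutive blocks of length $n$, the last possibly shorter. Each block of the Toeplitz matrix has norm at most $\tau_n$. If $\beta$ bounds the norms of the blocks outside the three central block diagonals, then
$$\tau_{n'}\le3\tau_n+\lceil n'/n\rceil\beta.\tag{3}$$
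In particular, for all $n,n'$,
$$\tau_{n'}\le3\tau_n+2n'\nu_n.\tag{4}$$

## 3. Slow frequencies repel

**Lemma 1.** Let $\xi\in\mathcal F(0,n]$ satisfy $|1-\xi|\le B$, where $B\ge1$, and $\mathbb E|1-\xi|\le\theta$. Suppose that $|\mathbb E[Fe^{itS_n}\xi G]|\le\delta$ for all $F,G$ as in the definition of $\nu_n$. Then for every integer $L\ge1$,
$$\nu_{2Ln}(t)\le\theta^L+LB^L\big(\delta+16\alpha(n)\big).$$

*Proof.* Let $\xi^{(l)}$ be $\xi$ shifted by $2(l-1)n$. Multiply the identity
$$1=\prod_{l=1}^L(1-\xi^{(l)})+\sum_{l=1}^L\xi^{(l)}\prod_{j<l}(1-\xi^{(j)})$$
by $Fe^{itS_{2Ln}}G$ and take expectations. The $l$-th term of the sum contributes at most $B^{l-1}\delta$. The first product contributes at most $\mathbb E\prod_l|1-\xi^{(l)}|$, which by (1) is at most $\theta^L+16LB^L\alpha(n)$. ∎

**Lemma 2.** For all sufficiently large $p$,
$$\nu_n(s)\le p^{-4000}\qquad\text{whenever }0<|s|\le1/p\text{ and }n\ge ps^{-2}.$$

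*Proof.* We may take $\mu=0$. Put $g=\lceil\varepsilon s^{-2}\rceil$, $k=\lceil\varepsilon^{-1}s^{-2}\rceil$ and $n'=k+2g$. Let
$$W=e^{isS(g,g+k]},\qquad \xi=e^{-isS_{n'}}(W-\mathbb EW).$$
Then $|1-\xi|\le3$. By (C), we can fix $\varepsilon>0$ so that for all small $s$,
$$\mathbb E|1-\xi|\le2\,\mathbb E|e^{isS_g}-1|+|f_k(s)|\le1/3.$$
By (1), Lemma 1 applies with $\delta=48\alpha(g)\le Cp^{-20000}$. Take $L=\lceil5000\log_3p\rceil$. For large $p$ we have $2Ln'\le ps^{-2}$, and
$$\nu_{2Ln'}(s)\le p^{-5000}+CLp^{-15000}\le p^{-4000}.\qquad∎$$

**Proposition 3.** There is an integer $p_0$ with the following property. If $p\ge p_0$ is an integer, $N\ge1$, and
$$\tau_N(t)\ge Np^{-60},\qquad\tau_N(t')\ge Np^{-60},$$
then either $|t-t'|>1/p$ or $|t-t'|\le p^{34}/\sqrt N$.

*Proof.* Suppose that $s=t-t'$ satisfies $p^{34}/\sqrt N<|s|\le1/p$. We derive a contradiction for large $p$.

*Step 1: choose a scale.* Put $n_0=\lfloor Np^{-66}\rfloor$. Then $n_0\ge p^4$ and $n_0\ge ps^{-2}$. Let
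$$n_j=n_0p^j,\qquad u_j=\max\{\tau_{n_j}(t),\tau_{n_j}(t')\}.$$
We have $u_0\le n_0$. Since $n_{67}\ge N$, we also have $u_{67}\ge p^6n_0$. Hence, for large $p$, there is a first $j\le66$ with $u_{j+1}>4u_j$.

Write $n=n_j$ and $u=u_j$, so $n\le N$. Subadditivity and the minimality of $j$ give
$$\frac{n}{2p^{60}}\le u\le4^{66}Np^{-66}.\tag{5}$$
After exchanging $t$ and $t'$ if necessary, $\tau_{np}(t')>4u$.

*Step 2: build a test function from $t'$.* By (3), there are blocks $I=(a-n,a]$ and $J=(b,b+n]$ in $(0,np]$, with $b-a\ge n$, and unit vectors $(c_k)$ and $(d_k)$, such that
$$Y=\sum_{k\in I}c_ke^{it'S_k},\qquad Z=\sum_{k\in J}d_ke^{it'S_k}$$
satisfy $|\mathbb EY\bar Z|\ge u/p$. Write
$$Y\bar Z=Y'\,e^{-it'S(a,b]}\,\overline{Z'},\qquad Y'=e^{-it'S_a}Y,\quad Z'=e^{-it'S_b}Z.\tag{6}$$
Here $Y'\in\mathcal F(0,a]$ and $Z'\in\mathcal F(b,np]$. Both are bounded by $\sqrt n$ and have second moment at most $u$.

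Let $\eta=Y\bar Z/\mathbb E[Y\bar Z]$. By (1) and (5),
$$\mathbb E\eta=1,\qquad|\eta|\le2p^{61},\qquad\mathbb E|\eta|^2\le\frac{p^2}{u^2}\big(u^2+16n^2\alpha(n)\big)\le2p^2.$$

*Step 3: deduce decay at $t$.* Let $\xi$ be the average of the shifts of $\eta$ by $2npl$, for $0\le l<p^4$. Then $\xi\in\mathcal F(0,n']$ with $n'=2np^5$. We have $|1-\xi|\le3p^{61}$ and
$$\mathbb E|1-\xi|^2\le2p^{-2}+64p^{122}\alpha(n)\le4p^{-2}.$$

By (6), the product of $e^{itS_{n'}}$ and $\eta$ has the form
$$(\text{an }\mathcal F_{\le a}\text{-measurable factor})\cdot e^{isS(a,b]}\cdot(\text{an }\mathcal F_{>b}\text{-measurable factor}).$$
The product of the sup norms of the two outer factors is at most $2p^{61}$. The same holds, with $a,b$ shifted, for each shift of $\eta$. By Lemma 2, the hypothesis of Lemma 1 therefore holds with
$$\delta=2p^{61}\nu_n(s)\le2p^{-3939}.$$
Taking $L=61$ gives
$$\nu_{122n'}(t)\le(2/p)^{61}+Cp^{3721}\big(p^{-3939}+\alpha(p^4)\big)\le Cp^{-61}.$$
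Finally, (4), subadditivity and (5) yield
$$\tau_N(t)\le3\tau_{122n'}(t)+CNp^{-61}\le Cp^5u+CNp^{-61}\le CNp^{-61}.$$
For large $p$ this contradicts $\tau_N(t)\ge Np^{-60}$. ∎

Fix $K>0$ and define
$$\Omega_p=\{t\in[-K,K]:\tau_N(t)\ge Np^{-60}\}.$$
Divide $[-K,K]$ into intervals of length at most $1/p$. Proposition 3 shows that $\Omega_p$ is covered by $Cp$ intervals of length $p^{34}/\sqrt N$. Writing $|\cdot|$ for Lebesgue measure, we obtain
$$|\Omega_p|\le Cp^{35}N^{-1/2},\qquad|\Omega_p-\Omega_p|\le Cp^{36}N^{-1/2}.\tag{7}$$

Let $p_j=2^jp_0$. Set $E_0=\Omega_{p_0}$ and $E_j=\Omega_{p_j}\setminus\Omega_{p_{j-1}}$ for $j\ge1$. These symmetric sets depend on $N$ and partition $[-K,K]$. On $E_j$ we have $\tau_N\le CNp_j^{-60}$. By (2) and (7),
$$\sum_{0\le n<N}\int_{-K}^K|f_n|^2\le\int_{-K}^K\tau_N\le C\sqrt N\sum_jp_j^{-25}\le C\sqrt N.\tag{8}$$

## 4. An $L^1$ bound for the characteristic function

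We first need a conditional form of Bessel's inequality.

**Lemma 4.** Suppose $\tau_N(t),\tau_N(t')\le T$. Let $n\ge0$, $g\ge1$, and
$$Z_{ab}=e^{itS(-a,0]+it'S(n,n+b]}.$$
For every event $\Gamma\in\mathcal F(0,n]$,
$$\sum_{0\le a,b<N}|\mathbb E[Z_{ab}1_\Gamma]|^2\le(T+g)^2\,\mathbb P(\Gamma)^2+CN^2\alpha(g)\,\mathbb P(\Gamma).$$

*Proof.* Partition $\{0,\dots,N-1\}$ into the singletons below $g$ and one remaining interval. Let $I,J$ be parts, and take $a,a'\in I$ and $b,b'\in J$. Then $Z_{ab}\overline{Z_{a'b'}}$ is the product of an $\mathcal F_{\le-g}$-measurable factor and an $\mathcal F_{>n+g}$-measurable factor. For a singleton part the corresponding factor is 1. By (1),
$$\mathbb E[1_\Gamma Z_{ab}\overline{Z_{a'b'}}]=\mathbb P(\Gamma)f_{a-a'}(t)f_{b-b'}(t')+O(\alpha(g)).$$
The main term is $\mathbb P(\Gamma)$ times a tensor product of two Toeplitz matrices. So for every unit vector $(c_{ab})$ on $I\times J$,
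$$\Big|\mathbb E\Big[1_\Gamma\sum c_{ab}Z_{ab}\Big]\Big|^2\le\mathbb P(\Gamma)\,\mathbb E\Big[1_\Gamma\Big|\sum c_{ab}Z_{ab}\Big|^2\Big]$$
$$\le\mathbb P(\Gamma)^2\tau_{|I|}(t)\tau_{|J|}(t')+C|I||J|\alpha(g)\,\mathbb P(\Gamma).$$
The supremum of the left side over $c$ is $\sum_{I\times J}|\mathbb E[Z_{ab}1_\Gamma]|^2$. Sum over $I$ and $J$, using $\sum_I\tau_{|I|}\le g+T$. ∎

**Proposition 5.** For all $N\ge2$ and $j\ge0$,
$$\int_{E_j}|f_N(t)|\,dt\le Cp_j^{-3}N^{-1/2}.$$

*Proof.* Write $E=E_j$ and $p=p_j$, and assume $E\neq\emptyset$. Then $p^{60}\le CN$, because $\tau_N\ge1$. Put $T=\sup_E\tau_N$ and $g=\lceil N^{1/60}\rceil$. Since $g\le2p(Np^{-60})^{1/60}$,
$$T+g\le CNp^{-59}.\tag{9}$$

*Step 1: slide the window.* This is a shifting argument in the manner of van der Corput. Let $H=\lfloor N/2\rfloor$ and
$$D_k=S(k,k+N]-S_N=S(N,N+k]-S_k,\qquad1\le k\le H.$$
Choose a deterministic measurable $w$ with $|w|=1_E$ and $wf_N=|f_N|$ on $E$. Define random functions
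$$v(t)=\frac{w(t)}H\sum_{k=1}^He^{itD_k},\qquad V(x)=\int v(t)e^{itx}\,dt.$$
Each $S_N+D_k$ has the law of $S_N$. Therefore
$$\int_E|f_N|=\mathbb EV(S_N)\le\big(\mathbb E\|V\|_\infty^4\big)^{1/4}.\tag{10}$$

Next, $|V(x)|^2=\int R(u)e^{iux}du$, where $R(u)=\int v(t)\overline{v(t-u)}\,dt$ vanishes outside $E-E$. By Cauchy–Schwarz,
$$\|V\|_\infty^4\le|E-E|\int|R|^2.\tag{11}$$

*Step 2: expand the fourth moment.* Since $E=-E$,
$$\mathbb E\int|R|^2\le H^{-4}\sum_{k_1,\dots,k_4=1}^H\ \int_{\substack{t_1,\dots,t_4\in E\\t_1+\dots+t_4=0}}\Big|\mathbb Ee^{i\sum_lt_lD_{k_l}}\Big|\,dt_1dt_2dt_3 .$$
By symmetry we may restrict to $k_1\le k_2\le k_3\le k_4$, at the cost of a factor 24. The two sums defining $D_k$ are separated by at least $H$ coordinates. So (1) and stationarity give
$$\mathbb Ee^{i\sum t_lD_{k_l}}=\big|\mathbb Ee^{i\sum t_lS_{k_l}}\big|^2+O(\alpha(H)).$$
Also
$$\sum_lt_lS_{k_l}=-t_1S(k_1,k_2]+(t_3+t_4)S(k_2,k_3]+t_4S(k_3,k_4].$$
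Change variables to $t=-t_1$, $u=t_3+t_4$ and $t'=t_4$, and let $a,n,b$ be the three gaps between the $k_l$. For given gaps there are at most $H$ positions. With $Z_{ab}$ as in Lemma 4,
$$\mathbb E\int|R|^2\le\frac C{N^3}\int_E\int_EQ(t,t')\,dt\,dt'+C\alpha(H),\tag{12}$$
where
$$Q(t,t')=\sum_{0\le n,a,b<N}\int_{-2K}^{2K}\big|\mathbb E[Z_{ab}e^{iuS_n}]\big|^2du.$$

*Step 3: bound $Q$.* Let $\Gamma_{n,y}=\{|S_n-y|\le1/(2K)\}$. The function $y\mapsto\mathbb E[Z_{ab}1_{\Gamma_{n,y}}]$ has Fourier transform
$$\frac{2\sin(u/2K)}u\,\mathbb E[Z_{ab}e^{iuS_n}].$$
The first factor is bounded below on $[-2K,2K]$. By Plancherel's theorem and Lemma 4,
$$Q\le C\sum_{0\le n<N}\int\Big((T+g)^2\,\mathbb P(\Gamma_{n,y})^2+N^2\alpha(g)\,\mathbb P(\Gamma_{n,y})\Big)dy.$$
Here $\int\mathbb P(\Gamma_{n,y})\,dy=1/K$. If $S_n'$ is an independent copy of $S_n$, Esseen's concentration inequality gives
$$\int\mathbb P(\Gamma_{n,y})^2dy\le K^{-1}\,\mathbb P(|S_n-S_n'|\le1/K)\le C\int_{-K}^K|f_n|^2.$$
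By (8), and since $N^3\alpha(g)\le C$, we conclude that $Q\le C(T+g)^2\sqrt N$.

Combining this with (7) and (9)–(12),
$$\Big(\int_E|f_N|\Big)^4\le C\,\frac{p^{36}}{\sqrt N}\cdot\frac1{N^3}\cdot\frac{p^{70}}N\cdot\frac{N^2}{p^{118}}\cdot\sqrt N+C\alpha(H)\le\frac C{p^{12}N^2}.$$
The last step uses $p^{60}\le CN$ to absorb $\alpha(H)$. ∎

## 5. Proofs of Theorems 1 and 2

For $r\in\mathcal R$, with associated $h$ and $\lambda$, we have
$$e^{irS_n}=\lambda^nh\,\overline{h_n}.\tag{13}$$

**The group $\mathcal R$ is discrete.** Choose a function $h'$ of finitely many coordinates with $|h'|\le1$ and $\mathbb E|h-h'|\le1/4$. By (13), $|\mathbb E[\overline{h'}e^{irS_k}h'_k]|\ge1/2$ for all $k$. Taking $k$ large shows that $\nu_n(r)\ge1/2$ for every $n$. By Lemma 2, $\mathcal R$ has no small nonzero elements.

**Near a resonance.** By (13),
$$f_N(r+u/\sqrt N)=\lambda^N\,\mathbb E\big[h\,e^{iuS_N/\sqrt N}\,\overline{h_N}\big].$$
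Approximate $h$ in $L^1$ by a function of $X_{-a},\dots,X_a$ bounded by 1. Delete the first and last $a+g+1$ summands of $S_N$. For fixed $a$ and $g$, the deletion costs $o(1)$, uniformly for bounded $u$. The expectation then factorizes up to $O(\alpha(g))$.

Letting $N$, then $g$, then $a$ tend to infinity gives
$$f_N(r+u/\sqrt N)=\lambda^N|\mathbb Eh|^2f_N(u/\sqrt N)+o(1).$$
Using the case $u=0$ and (C), we obtain, uniformly for bounded $u$,
$$f_N(r+u/\sqrt N)=f_N(r)\gamma_N(u/\sqrt N)+o(1).\tag{14}$$

**Away from resonances.** By subadditivity, $\rho(t)=\lim_n\tau_n(t)/n$ exists and equals $\inf_n\tau_n(t)/n$.

Consider the unitary operator $U_th=e^{itX_1}h_1$ on $L^2$. By ergodicity its eigenfunctions have constant modulus, so it has none when $t\notin\mathcal R$. Since $f_n(t)=\langle U_t^n1,1\rangle$, Wiener's lemma and (2) give $\rho(t)=0$ for $t\notin\mathcal R$. Thus
$$\mathcal R_+=\{t\in[-K,K]:\rho(t)>0\}$$
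is a finite subset of $\mathcal R$.

On any compact set where $\rho=0$, the convergence $\tau_N/N\to0$ is uniform. Indeed, an inequality $\tau_n(t)<\varepsilon n$ persists in a neighbourhood of $t$. There it implies $\tau_N<2\varepsilon N$ for all $N\ge n$.

**Proof of Theorem 1.** Take $p=p_J$ so large that $\rho\ge p^{-60}$ on $\mathcal R_+$. Then $\mathcal R_+\subset\Omega_p$ for every $N$. For large $N$, uniform convergence puts every point of $\Omega_p$ within $1/p$ of $\mathcal R_+$. Proposition 3 then puts it within $p^{34}/\sqrt N$ of $\mathcal R_+$.

Fix $A\ge p^{34}$. By (14), the points within $A/\sqrt N$ of $\mathcal R$ contribute $o(1)$ to the expression in Theorem 1. The remaining points lie in $\bigcup_{j>J}E_j$. By Proposition 5 they contribute at most
$$Cp^{-3}+C\int_{|u|>A}e^{-\sigma^2u^2/2}du+o(1).$$
Let $N$, then $A$, then $J$ tend to infinity. ∎

**Proof of Theorem 2.** (a) The function $\sum_rf_N(r)\gamma_N(t-r)$ is $2\pi$-periodic. Its $j$-th Fourier coefficient is
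$$\varphi_N(j)\sum_{r\in\mathcal R\cap[0,2\pi)}f_N(r)e^{-irj}=q\,\mathbb P(S_N\equiv j\bmod q)\,\varphi_N(j).\tag{15}$$
Theorem 1 with $K=\pi$ proves the asymptotic formula, and hence 3 ⇒ 1. To get 1 ⇒ 2, sum over $|j-N\mu|\le A\sqrt N$ and use (C) for the tails. The implication 2 ⇒ 3 follows by Riemann summation.

(b) Suppose $f_N(t)\to0$ for all $t\ne0$. Theorem 1 gives $\sqrt N\int_{-K}^K|f_N-\gamma_N|\to0$ for every $K$. Hence, for every continuous integrable $\psi$ with compactly supported Fourier transform,
$$\sqrt N\sup_x\Big|\mathbb E\psi(S_N-x)-\varphi_N(x)\int\psi\Big|\to0.$$
The indicator of an interval lies between two such functions whose integrals are arbitrarily close (the Beurling–Selberg functions). This proves the local theorem, which is due to Stone [19] in the independent case.

Conversely, fix $t\ne0$ and $k\ge2$, and apply the local theorem with $\ell=2\pi/(k|t|)$. As in part (a), $\lceil S_N/\ell\rceil$ is asymptotically uniform modulo $k$. So $\limsup|f_N(t)|\le2\pi/k$, and $k$ is arbitrary. ∎

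## 6. Proof of Theorem 3

Condition (C) holds with $\mu=0$. Davydov's inequality, applied across the largest gap between the indices, shows that $\mathbb EX_jX_k$ and $\mathbb EX_jX_kX_l$ are $O((1+d)^{-2500})$, where $d$ is the diameter of the index set. Hence $v_N=N\sigma^2+O(1)$ and $\kappa_N=O(N)$. Put
$$G_N(t)=e^{-v_Nt^2/2}(1-i\kappa_Nt^3/6).$$
By Esseen's smoothing inequality, the error in the expansion of Theorem 3 is at most
$$\frac1\pi\int_{-K}^K\frac{|f_N(t)-G_N(t)|}{|t|}\,dt+\frac{C_0}{K\sqrt N},\tag{16}$$
where $C_0$ does not depend on $K$. For $|t|\ge N^{-0.49}$ the contribution of $G_N$ is negligible. We split the integral into three ranges.

**The range $|t|\le N^{-0.49}$.** Here we use the Stein–Tikhomirov method [21]. Let $g=\lceil N^{0.01}\rceil$ and fix $k\in[1,N]$. Using only indices in $[1,N]$, let $T_1$ be the sum of the $X_j$ with $|j-k|\le g$. For $l=2,3$, let $T_l$ be the sum over $(l-1)g<|j-k|\le lg$. Put
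$$\zeta_l=e^{itT_l}-1,\qquad e_l=e^{it(S_N-T_1-\dots-T_l)}.$$
Then
$$e^{itS_N}=e_1+\zeta_1e_2+\zeta_1\zeta_2e_3+\zeta_1\zeta_2\zeta_3e_3.$$
Each $e_l$ is a product of a left factor and a right factor. Davydov's inequality on each side, and Hölder's inequality for the last term, give
$$\mathbb E[X_ke^{itS_N}]=\mathbb E[X_k\zeta_1]\,\mathbb Ee_2+\mathbb E[X_k\zeta_1\zeta_2]\,\mathbb Ee_3+O\big(g^3|t|^3+\alpha(g)^{3/4}\big).$$
Clearly $\mathbb Ee_3=f_N(t)+O(g|t|)$. Since $\mathbb E(T_1+T_2)=0$, we also have
$$f_N(t)-\mathbb Ee_2=\mathbb E\big[(e^{it(T_1+T_2)}-1)e_3\big]+O(g^2t^2)=O\big(g^2t^2+\alpha(g)\big).$$
Taylor's formula now gives
$$\mathbb E[X_ke^{itS_N}]=\Big(it\,\mathbb EX_kT_1-\frac{t^2}2\mathbb EX_k(T_1^2+2T_1T_2)\Big)f_N(t)+O(g^3|t|^3+N^{-20}).$$
The two expectations on the right equal $\mathbb EX_kS_N$ and $\mathbb EX_kS_N^2$ up to $O(N^{-20})$, because the omitted index sets have diameter greater than $g$. Summing over $k$,
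$$f_N'(t)=\big(-v_Nt-\tfrac i2\kappa_Nt^2\big)f_N(t)+O(Ng^3|t|^3+N^{-10}).$$
Solving this equation with $f_N(0)=1$ gives
$$f_N(t)=e^{-v_Nt^2/2-i\kappa_Nt^3/6}+O(Ng^3t^4+N^{-10}|t|).$$
The exponential differs from $G_N$ by $O(N^2t^6e^{-v_Nt^2/2})$. So this range contributes $O(N^{-0.93})$ to (16).

**The range $N^{-0.49}\le|t|\le N^{-0.01}$.** Lemma 2 with $p=\lfloor N^{0.01}\rfloor$ gives $|f_N(t)|=O(N^{-40})$.

**The range $N^{-0.01}\le|t|\le K$.** Suppose $t\in E_j$. Since $\tau_N(0)=N$, Proposition 3 gives either $|t|>1/p_j$ or $p_j^{34}\ge N^{0.49}$. In both cases $1/|t|\le p_j$. By Proposition 5, the contribution of $E_j$ is at most $Cp_j^{-2}N^{-1/2}$.

Summing over $j$ shows that (16) is $O(N^{-1/2})$. The Edgeworth correction is also $O(N^{-1/2})$, so the Berry–Esseen bound follows.

Suppose now that $f_N(t)\to0$ for all $t\neq0$. In the last range, the sets $E_j$ with $j\le J$ lie in $\{|t|\ge1/p_J\}$, so they contribute $o(N^{-1/2})$ by Theorem 1. The others contribute at most $Cp_J^{-2}N^{-1/2}$. Hence the integral in (16) is $o(N^{-1/2})$ for every $K$. Letting $K\to\infty$ proves the expansion. ∎

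## 7. Proof of Theorem 4

Call a bounded $\phi\in\mathcal F(a,b]$, with $b-a\ge m$, *null on $(a,b]$* if $\mathbb E[F\phi G]=0$ for all bounded $F\in\mathcal F_{\le a}$ and $G\in\mathcal F_{>b}$. Since such $F$ and $G$ are independent, the identity extends to integrable $F,G$.

Let $\phi$ be null on $(0,n]$. Repeat the proof of Lemma 1 with $\xi=e^{-itS_n}\phi$, using the blocks $((2l-1)n,2ln]$. By $m$-dependence there are no error terms. For $k\ge(2L+1)n$ and integrable $F\in\mathcal F_{\le0}$, $G\in\mathcal F_{>k}$, we obtain
$$|\mathbb E[Fe^{itS_k}G]|\le\big(\mathbb E|e^{itS_n}-\phi|\big)^L\,\mathbb E|F|\,\mathbb E|G|.\tag{17}$$
For small $s$, the function $W-\mathbb EW$ in the proof of Lemma 2 is null. So there is $s_0>0$ such that
$$|\mathbb E[Fe^{isS_k}G]|\le Ce^{-cks^2}\,\mathbb E|F|\,\mathbb E|G|\qquad(|s|\le s_0,\ k\ge m).\tag{18}$$

**Step 1: exponential decay off $\mathcal R$.** Fix $t$. Suppose that on every interval $(a,b]$, every null function is orthogonal to $e^{itS(a,b]}$. We show that $t\in\mathcal R$.

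Under this assumption $e^{itS_m}$ is not null. By approximation, there are $F\in\mathcal F(-a,0]$ and $G\in\mathcal F(0,a]$, bounded by 1, such that $c_n=\mathbb E[Fe^{itS_n}G_n]$ satisfies $c_m\neq0$. For large $n$, the function
$$\psi=G_m\,e^{-itS(m,n-m]}\,F_{n-m}$$
is $\mathcal F(m,n-m]$-measurable, and so is independent of $\mathcal F_{\le0}\vee\mathcal F_{>n}$. Therefore
$$Fe^{-itS(-a,0]}\,(\psi-\mathbb E\psi)\,e^{-itS(n,n+a]}G_n$$
and its conjugate are null on $(-a,n+a]$. For large $n$, orthogonality and $m$-dependence give
$$0=\mathbb E[Fe^{itS_n}(\psi-\mathbb E\psi)G_n]=c_m^2-c_n\,\mathbb E\psi.$$
Thus $|\langle U_t^nG,\bar F\rangle|=|c_n|\ge|c_m|^2$ for all large $n$. By Wiener's lemma $U_t$ has an eigenfunction, so $t\in\mathcal R$.

Consequently, if $t\notin\mathcal R$, some null function on some $(0,n]$ is not orthogonal to $e^{itS_n}$. A scalar multiple $\phi$ of it satisfies $\|e^{itS_n}-\phi\|_2<1$, and this persists for nearby $t$. By (17), $f_N$ is $O(e^{-cN})$ on compact sets disjoint from $\mathcal R$. The same holds for $f_N'=i\sum_k\mathbb E[X_ke^{itS_N}]$, by applying (17) on the longer side of each $k$.

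**Step 2: near $r\in\mathcal R$.** By (13), $h=\lambda^{-k}e^{irS_k}h_k$. Approximating $h$ by functions of finitely many coordinates and letting $k\to\infty$ shows that $h\in\mathcal F_{>0}$, up to null sets. Symmetrically, $h\in\mathcal F_{\le0}$. In particular,
$$|f_N(r)|=|\mathbb Eh|^2\qquad\text{for all }N\ge m.\tag{19}$$

Put $\Psi(s)=\mathbb E[h\,\overline{h_N}\,e^{is(S_N-N\mu)}]$, so that $f_N(r+s)=\lambda^Ne^{iN\mu s}\Psi(s)$. To compute $\Psi'$, use the notation of Section 6 for the centred variables, with $g=m$ and frequency $s$. Write
$$e^{is(S_N-N\mu)}=e_1+\zeta_1e_2+\zeta_1\zeta_2e_2.$$
For $3m<k\le N-3m$, multiply by $(X_k-\mu)h\overline{h_N}$ and take expectations. We apply (18) on the longer side of $k$.

* The first term vanishes by independence.
* The second equals $\big(is\sigma^2+O(s^2)\big)\big(\Psi(s)+O(|s|e^{-cNs^2})\big)$.
* The third is $O(s^2e^{-cNs^2})$.

Each of the remaining $O(1)$ indices $k$ contributes $O(e^{-cNs^2})$, and $\Psi(s)$ obeys the same bound. After decreasing $c$,
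$$\Psi'(s)=-N\sigma^2s\,\Psi(s)+O(e^{-cNs^2})\qquad(|s|\le s_0).$$
Hence $\Delta(s)=\Psi(s)-\Psi(0)e^{-N\sigma^2s^2/2}$ satisfies, with a smaller $c$,
$$|\Delta(s)|\le C|s|e^{-cNs^2},\qquad|\Delta'(s)|\le Ce^{-cNs^2}.$$

**Step 3: inversion.** Let $b_j$ be the difference between $\mathbb P(S_N=j)$ and (15), and let $B(t)=\sum_jb_je^{it(j-N\mu)}$. Cauchy–Schwarz with weights $1+(j-N\mu)^2/N$, followed by Parseval's identity, gives the inversion inequality used in [4]:
$$\Big(\sum_j|b_j|\Big)^2\le C\sqrt N\int_{-\pi}^{\pi}\Big(|B|^2+\frac{|B'|^2}N\Big)dt.$$
By Steps 1 and 2 the right side is $O(1/N)$. This proves the first assertion.

By (19), if $S_m$ is uniform modulo $q$, then so is $S_N$ for every $N\ge m$. Otherwise $S_N$ is not asymptotically uniform modulo $q$, and Theorem 2(a) shows that the distance does not tend to zero. ∎
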